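# The scheme-theoretic Humphreys conjecture and tensor cells for all $p>h$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simply connected semisimple group in characteristic $p$ greater than the Coxeter number. We prove that the annihilator of $\operatorname{Ext}^\bullet_{G_1}(T,T)$, for $T$ an indecomposable tilting module, is the prime ideal of the nilpotent orbit closure predicted by Humphreys. This settles Humphreys' conjecture and both of its scheme-theoretic refinements for $p>h$ in all types. We also prove the Achar–Hardesty–Riche conjecture classifying antispherical $p$-cells.

## 1. Introduction

Let $G$ be a simply connected semisimple group over an algebraically closed field $k$ of characteristic $p>h$, where $h$ is the largest Coxeter number of a simple factor. Let $G_1$ be the Frobenius kernel, $\dot G=G/G_1$, $\mathfrak g=\operatorname{Lie}\dot G$, and $\mathcal N\subset\mathfrak g$ the nilpotent cone. Then
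$$R:=H^\bullet(G_1,k)\cong k[\mathcal N],$$
with linear functions in degree 2. The *support variety* $V(M)\subset\mathcal N$ of a $G$-module or bounded complex $M$ is the support of the $R$-module $\operatorname{Ext}^\bullet_{G_1}(M,M)$.

A dominant weight $\lambda$ lies in the lower closure of the alcove of $w\cdot0$ for a unique $w$ in the affine Weyl group. Let $\mathscr O_\lambda=\mathscr O_w$ be the nilpotent orbit attached by Lusztig's bijection to the two-sided cell of $w$. Humphreys [Hu] conjectured that the indecomposable tilting module $T(\lambda)$ satisfies $V(T(\lambda))=\overline{\mathscr O_\lambda}$. The *relative* version concerns $H^\bullet(G_1,T(\lambda))$ instead. The *scheme-theoretic* versions assert in addition that the annihilators are radical.

### Previous results

- Bezrukavnikov [Be] computed the cohomology of tilting modules for quantum groups at a root of unity. This gives the quantum analogue of the conjecture; see [AHR1, §8.4].
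- Hardesty [Ha] proved the conjecture in type $A$.
- Achar, Hardesty and Riche [AHR1] proved $V(T(\lambda))\supset\overline{\mathscr O_\lambda}$ for $p>h$. They proved equality for $p$ above a non-explicit bound, and in type $C_2$ for $p>5$.
- Achar and Hardesty proved the set-theoretic relative version for $p>h$ [AH2], and the scheme-theoretic relative version in type $A$ [AH1].

For general $G$ and $p>h$, the original conjecture and both scheme-theoretic versions remained open. They are Conjectures 3.3, 3.6 and 3.7 in the ICM 2026 survey of Achar and Riche [AR3].

### New results

**Theorem A.** *For every $p>h$ and every dominant $\lambda$,*
$$\operatorname{Ann}_R\operatorname{Ext}^\bullet_{G_1}(T(\lambda),T(\lambda))=I(\overline{\mathscr O_\lambda}).$$
*In particular $V(T(\lambda))=\overline{\mathscr O_\lambda}$. If $H^\bullet(G_1,T(\lambda))\neq0$, its annihilator is also $I(\overline{\mathscr O_\lambda})$.*

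A bounded complex of tilting modules is *minimal* if no component of its differential between indecomposable summands is an isomorphism. The main tool is the following.

**Theorem B.** *If $X$ is a minimal complex of tilting $G$-modules, then $V(X)=\bigcup_iV(X^i)$.*

For tilting modules over any of the groups considered here, write $T\le T'$ if $T$ is a summand of $T'\otimes T''$ for some tilting $T''$. The resulting equivalence classes of indecomposables are the *tensor cells*. By [AH2], the indecomposable tilting $G$-modules with nonzero $G_1$-cohomology can be labelled $T(C,\tau)$. Here $C$ is a nilpotent orbit and $\tau$ is an indecomposable tilting module for its reductive centralizer $H_C$.

**Theorem C.** *We have $V(T(C,\tau))=\overline C$, and every tensor cell of $G$ contains some $T(C,\tau)$. Moreover,*
$$T(C,\tau)\le T(C,\tau')\iff\tau\le\tau'.$$
*Thus the tensor cells of $G$ correspond bijectively to pairs consisting of an orbit $C$ and a tensor cell of $H_C$.*

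Tensor cells of $G$ correspond to antispherical $p$-cells [AHR2, Theorem 4.1], and the labelling above is the Lusztig–Vogan bijection [AH2]. So Theorem C proves [AHR2, Conjecture 5.5]. The fact that every cell contains some $T(C,\tau)$ was already known [AHR1, Lemma 8.8].

Theorem B lets us bound the support of $T(w\cdot0)$ using any complex with the same character as the quantum tilting module. We obtain such a complex from Bezrukavnikov's sheaves by reduction modulo $p$ (§4). Reducedness comes from an obstruction argument (§6). The obstruction groups vanish by an estimate that uses the inequality $p>h$ (§5).

## 2. Conventions and results used

Numbered references to papers on arXiv follow the arXiv versions.

### 2.1. Representations

For $M\in D^b(\operatorname{Rep}G)$ put $\mathbb H(M)=H^\bullet(G_1,M)$. This is a finitely generated graded $\dot G$-equivariant $R$-module, which we also view as a sheaf on $\mathcal N$. The action of $R$ on Ext groups commutes with composition and tensor products. Hence the annihilator of $\operatorname{Ext}^\bullet_{G_1}(M,M)$ is that of $\mathrm{id}_M$, and
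$$\operatorname{supp}\mathbb H(M)\subset V(M)=V(M^*)=\operatorname{supp}\mathbb H(M^*\otimes M),\qquad V(M\otimes M')\subset V(M).$$
In a distinguished triangle, the support variety of each term lies in the union of the other two.

Tilting modules are closed under tensor products and duals, and $K^b(\operatorname{Tilt}G)\cong D^b(\operatorname{Rep}G)$. Every bounded complex of tilting modules is the direct sum of a contractible complex and a minimal one, unique up to isomorphism. An endomorphism of a minimal complex that is homotopic to the identity is invertible in each degree. Gruber [Gr] used minimal complexes to study tensor ideals for quantum groups.

### 2.2. Coherent sheaves

Let $\pi:\tilde{\mathcal N}\to\mathcal N$ be the Springer resolution, $i:\mathcal N\to\mathfrak g$ the inclusion, and $\mu=i\pi$. Let $t\in\mathbb G_m$ act on $\mathfrak g$ by $t^{-2}$. Write $D(Y)=D^b\operatorname{Coh}^{\dot G\times\mathbb G_m}(Y)$. All functors are derived.

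The grading shift is $(M\langle b\rangle)_j=M_{j+b}$. We use total degrees:
$$\mathbb H^n(A)=\bigoplus_{a+b=n}H^a(Y,A)_b,\qquad \operatorname{Hom}^n(A,A')=\bigoplus_{a+b=n}\operatorname{Hom}(A,A'[a]\langle b\rangle).$$

Achar and Riche construct a triangulated functor $\Phi:D(\tilde{\mathcal N})\to D^b(\operatorname{Rep}G)$ with the following properties ([AR1, Theorems 1.1 and 1.2 and their construction]; see also [AHR1, §9] and [AR2, §9]).

- **(F1)** There is a natural isomorphism $\Phi(A\langle1\rangle)\cong\Phi(A)[1]$, inducing $\operatorname{Hom}^n(A,A')\cong\operatorname{Ext}^n_G(\Phi A,\Phi A')$.
- **(F2)** $\Phi(\mathcal O(\nu))\cong R\operatorname{Ind}_B^G(p\nu)$. Also $\Phi(A\otimes V)\cong\Phi(A)\otimes V^{(1)}$, naturally in $A$ and $V\in\operatorname{Rep}\dot G$, where $V^{(1)}$ is the pullback to $G$.
- **(F3)** $\mathbb H(\Phi A)\cong\mathbb H(A)$ naturally, as graded equivariant $R$-modules.

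### 2.3. Orbits

For an orbit $C$, choose $x\in C$ and an associated cocharacter $\phi$. Let $H=H_C$ be the common centralizer of $x$ and $\phi$ in $\dot G$. The stabilizer of $x$ in $\dot G\times\mathbb G_m$ is the semidirect product of $H\times\mathbb G_m$ and a unipotent group, with $\mathbb G_m$ embedded by $t\mapsto(\phi(t),t)$.

The *weights* of an equivariant bundle on $C$ are the weights of this $\mathbb G_m$ on its fibre at $x$. An $H$-module $L$ defines a bundle $L_C$ of weight zero. We view $L_C$ as a sheaf on any invariant open subset of $\mathcal N$ or $\mathfrak g$ in which $C$ is closed. The irreducible bundles are the $L_C\langle-j\rangle$ with $L$ irreducible; such a bundle has weight $j$.

- **(O1)** $H^\circ$ is reductive and $p\nmid|H/H^\circ|$. The facts on tilting complexes in §2.1 hold for $H$. Tilting $H$-modules are tilting over $H^\circ$, and $\operatorname{Ext}_H=(\operatorname{Ext}_{H^\circ})^{H/H^\circ}$ ([AH2, §§2–3], [AHR2, §5.1]).
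- **(O2)** Tilting $\dot G$-modules restrict to tilting $H$-modules [AH2, Theorem 3.1].
- **(O3)** Put $N=\mathfrak g/[x,\mathfrak g]$. The weights of $N^*$ are at least 2. For $\sigma$ tilting and $n\ge a\ge1$, we have $\operatorname{Ext}^n_H(\sigma,\Lambda^aN)=0$ [AH2, Lemma 4.1].

### 2.4. The theorem of Achar and Hardesty

For each orbit $C$ and each indecomposable tilting $H_C$-module $\tau$, there is an object $S(C,\tau)\in D(\mathcal N)$ with the following properties. These are the main results of [AH2], building on [AHR1, AH1]. We normalize by a shift $[a]\langle-a\rangle$, which preserves total degrees.

- **(S1)** $S(C,\tau)$ has support $\overline C$, and its restriction to $\mathcal N\setminus\partial C$ is $\tau_C$.
- **(S2)** The objects $S(C,\tau)[a]\langle-a\rangle$ are the indecomposables in the coheart of a bounded co-$t$-structure. In particular, $\operatorname{Hom}^n$ between two of them vanishes for $n>0$.
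- **(S3)** The pairs $(C,\tau)$ correspond bijectively to the indecomposable tilting $G$-modules $T(C,\tau)$ with nonzero $\mathbb H$. For each pair there is $E(C,\tau)\in D(\tilde{\mathcal N})$ with $\Phi E(C,\tau)\cong T(C,\tau)$ and $\pi_*E(C,\tau)\cong S(C,\tau)$.

### 2.5. The quantum case

Let $\zeta\in\mathbb C$ be a primitive $p$-th root of unity. There is a functor $\Psi$ from equivariant complexes on $\tilde{\mathcal N}_{\mathbb C}$ to complexes of modules over Lusztig's quantum group, satisfying the analogues of (F1) and (F2) ([ABG], [Be, §3.1]).

By the main theorem of [Be], the quantum tilting module $T_\zeta(w\cdot0)$ is $\Psi(E_w)$ for some complex $E_w$. Its support variety is the closure of the complex orbit $\mathscr O_w$ ([Be], [AHR1, §8.4]). Orbits over $\mathbb C$ and over $k$ are identified by the Bala–Carter classification, which preserves dimension.

## 3. Supports of minimal complexes

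Fix an orbit $C$. Let $U_C\subset\mathcal N$ be the union of the orbits whose closure contains $C$. It is open, and $C$ is closed in it.

Let $\mathcal T_C$ be the category of tilting modules having no summand $T(C',\tau')$ with $C\subset\partial C'$. For $T\in\mathcal T_C$, properties (F3), (S1) and (S3) give
$$\mathbb H(T)|_{U_C}=(F_CT)_C$$
for a tilting $H_C$-module $F_CT$. The additive functor $F_C$ sends $T(C,\tau)$ to $\tau$ and kills all other indecomposables of $\mathcal T_C$.

The functor $F_C$ sends minimal complexes to minimal complexes. Indeed, distinct modules $T(C,\tau)$ have non-isomorphic indecomposable images, and a non-invertible endomorphism of $T(C,\tau)$ is nilpotent.

**Lemma 3.1.** *Let $X$ be a bounded complex in $\mathcal T_C$. Then $\mathbb H(X)|_{U_C}$ has a natural finite filtration with subquotients $H^n(F_CX)_C\langle-n\rangle$. In particular, if $\mathbb H(X)|_{U_C}$ is a vector bundle on $C$, then $H^n(F_CX)$ is naturally the weight $n$ subspace of its fibre.*

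*Proof.* The filtration of $X$ by its subcomplexes $X^{\ge n}$ gives a spectral sequence of graded equivariant $R$-modules converging to $\mathbb H(X)$. Its first page is $E_1^n=\mathbb H(X^n[-n])$, and $d_r:E_r^n\to E_r^{n+r}$ has degree 1.

Restrict to $U_C$. Then $E_1^n=(F_CX^n)_C\langle-n\rangle$ is a bundle of weight $n$, so every $E_r^n$ has weight $n$. Since $d_r$ raises weights by 1, it vanishes for $r\ge2$. The differential $d_1$ is that of $F_CX$. ∎

**Lemma 3.2.** *If $X$ is minimal and $T(C,\tau)$ is a summand of a term of $X$, then $C\subset\operatorname{supp}\mathbb H(X)$.*

*Proof.* Supports are closed, so we may assume $C$ is maximal among the orbits that occur. Then $X$ is a complex in $\mathcal T_C$, and $F_CX$ is a nonzero minimal complex of tilting $H_C$-modules. Such a complex is not acyclic. Apply Lemma 3.1. ∎

Lemma 3.2 says nothing about summands with zero cohomology. We reach those by duality.

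**Lemma 3.3.** *Let $X$ be minimal, and let $Y$ be the minimal complex of $X^*\otimes X$. For each indecomposable summand $T$ of a term of $X$, there are a summand $T_0=T(C_0,\tau_0)$ of $Y^0$ and a $G$-map $u:k\to T_0$ such that*
$$\mathrm{id}_T\otimes u:T\to T\otimes T_0$$
*is a split monomorphism. Moreover $C_0\subset V(X)$.*

*Proof.* Coevaluation gives a chain map $\eta:k\to Y$. The composite
$$X\xrightarrow{\mathrm{id}\otimes\eta}X\otimes Y\longrightarrow X\otimes X^*\otimes X\xrightarrow{\mathrm{ev}\otimes\mathrm{id}}X$$
is homotopic to the identity, so it is invertible in each degree. Hence $\mathrm{id}\otimes\eta:X^n\to X^n\otimes Y^0$ is a split monomorphism. The same then holds for $T$.

Write $Y^0=\bigoplus T_j$ with $T_j$ indecomposable, and $\eta=(u_j)$. Then $\mathrm{id}_T=\sum r_j\circ(\mathrm{id}_T\otimes u_j)$ for some maps $r_j$. As $\operatorname{End}_G(T)$ is local, one term is invertible.

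For that $j$ we have $u_j\ne0$. So $\mathbb H(T_j)\neq0$, and $T_j=T(C_0,\tau_0)$ for some pair. Lemma 3.2 gives $C_0\subset\operatorname{supp}\mathbb H(Y)=V(X)$. ∎

**Proof of Theorem B.** The inclusion $V(X)\subset\bigcup V(X^i)$ is clear. Conversely, take $T$ and $u$ as in Lemma 3.3. The class $u\in\mathbb H(T_0)$ is killed by a power of $I(\overline{C_0})$. That power kills $\mathrm{id}_T\otimes u$, and therefore kills $\mathrm{id}_T$. Thus $V(T)\subset\overline{C_0}\subset V(X)$. ∎

By Theorem B, an object $M$ with $V(M)\subset\overline C$ has its minimal complex in $\mathcal T_C$. Thus $F_C$ extends to a triangulated functor
$$F_C:\{M\in D^b(\operatorname{Rep}G):V(M)\subset\overline C\}\longrightarrow K^b(\operatorname{Tilt}H_C).$$

For $P\in D(\mathfrak g)$ put $\Theta P=\Phi(\mu^*P)$. The category $D(\mathfrak g)$ is generated by the objects $V\otimes\mathcal O\langle b\rangle$, so $\Theta P$ is an iterated extension of shifts of $G_1$-trivial modules. Together with (F3) and $\pi_*\mathcal O=\mathcal O$, this gives
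$$V(\Theta P)=\operatorname{supp}\mathbb H(\Theta P),\qquad \mathbb H(\Theta P)=\mathbb H(i^*P).\tag{1}$$

The cone $\mathcal N$ is the complete intersection defined by the basic invariants. Let $J$ be their span, a trivial $\dot G$-module in positive degrees. If $P$ is a coherent sheaf on $\mathcal N$, viewed on $\mathfrak g$, the Koszul resolution gives
$$\mathcal H^{-a}(i^*P)=P\otimes\Lambda^aJ.\tag{2}$$

For each tilting $H_C$-module $\tau$, choose an equivariant coherent sheaf $P_\tau$ on the reduced variety $\overline C$ extending $\tau_C$.

**Proposition 3.4.**

1. *$T(C,\tau)$ occurs in the minimal complex of $\Theta P_\tau$, and $V(T(C,\tau))=\overline C$.*
2. *Every indecomposable tilting module $T$ lies in the tensor cell of some $T(C,\tau)$. In particular, $V(T)$ is irreducible.*

*Proof.* By equation (1), $V(\Theta P_\tau)\subset\overline C$. By equation (2) and Lemma 3.1, the cohomology modules of $F_C(\Theta P_\tau)$ are sums of copies of $\tau$, not all zero. Tilting modules have no higher extensions, so this complex is a sum of shifts of $\tau$.

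Hence $T(C,\tau)$ occurs in the minimal complex of $\Theta P_\tau$, and Theorem B gives $V(T(C,\tau))\subset\overline C$. The opposite inclusion follows from (S1) and (S3).

For the second assertion, apply Lemma 3.3 to $X=T$. Then $T_0$ is a summand of $T^*\otimes T$, and $T$ is a summand of $T\otimes T_0$. ∎

## 4. The support variety

**Lemma 4.1.** *For $A\in D(\tilde{\mathcal N})$ we have $\dim V(\Phi A)=\dim\pi(\operatorname{supp}A)$. The same holds for $\Psi$.*

*Proof.* Let $V$ run over the finite-dimensional submodules of the regular representation $k[\dot G]$. Shapiro's lemma, (F1) and (F2) give
$$\operatorname{Ext}^n_{G_1}(\Phi A,\Phi A)=\varinjlim_V\operatorname{Ext}^n_G(\Phi A,\Phi A\otimes V^{(1)})=\varinjlim_V\operatorname{Hom}^n(A,A\otimes V).$$
The last term is $\mathbb H^n(R\mathcal Hom(A,A))$. So the finitely generated graded $R$-modules $\operatorname{Ext}^\bullet_{G_1}(\Phi A,\Phi A)$ and $\mathbb H(R\mathcal Hom(A,A))$ have the same Hilbert series. Their supports therefore have the same dimension.

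The second module vanishes on a principal open set exactly when $\mathrm{id}_A$ vanishes on its preimage. Its support is thus $\pi(\operatorname{supp}A)$.

The quantum proof is identical, with the small quantum group in place of $G_1$. ∎

**Proposition 4.2.** *$V(T(\lambda))=\overline{\mathscr O_\lambda}$ for all dominant $\lambda$.*

*Proof.* The variety $V(T(\lambda))$ is constant on lower closures of alcoves [An, Proposition 8], so assume $\lambda=w\cdot0$. It contains $\overline{\mathscr O_w}$ by [AHR1, Theorem 1.1(1)], and it is irreducible by Proposition 3.4. It remains to show that its dimension is at most $d=\dim\mathscr O_w$.

Let $\mathcal M^j$ be the cohomology sheaves of $E_w$. By §2.5 and Lemma 4.1, $\dim\pi(\operatorname{supp}\mathcal M^j)\le d$. These sheaves are defined over a finitely generated field $K\subset\mathbb C$. Choose a discrete valuation ring $\mathfrak o$ with fraction field $K$ and residue characteristic $p$. Enlarging the algebraically closed field $k$ does not affect the assertion, so assume that $k$ contains the residue field.

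Let $\mathfrak n$ be the nilradical of the Borel subalgebra. An equivariant coherent sheaf on $\tilde{\mathcal N}_K$ is the same as a finitely generated graded Borel-equivariant $K[\mathfrak n]$-module. In the module corresponding to $\mathcal M^j$, choose a finite-dimensional generating subrepresentation and a stable graded $\mathfrak o$-lattice in it. The $\mathfrak o[\mathfrak n]$-submodule generated by this lattice is a flat equivariant model of $\mathcal M^j$. Its reduction $\mathcal M^j_k$ has two properties.

First, $\dim\pi(\operatorname{supp}\mathcal M^j_k)\le d$. Indeed, the support of a flat model is the closure of its generic fibre. The same holds for its image under the proper map to $\mathfrak g_{\mathfrak o}$, so the special fibre of that image has dimension at most $d$.

Second, the modules corresponding to $\mathcal M^j$ and $\mathcal M^j_k$ have the same graded character. They therefore have the same expansion in the basis $[\mathcal O(\nu)\langle b\rangle]$ of the Grothendieck group.

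Put $M=\bigoplus_j\Phi(\mathcal M^j_k)[-j]$. Then $\dim V(M)\le d$ by Lemma 4.1. Both $\Phi$ and $\Psi$ send $\mathcal O(\nu)\langle b\rangle$ to a complex with Euler character $(-1)^b\chi(p\nu)$, where $\chi$ is Weyl's character. Hence the minimal complex $X$ of $M$ satisfies
$$\sum_n(-1)^n\operatorname{ch}X^n=\operatorname{ch}T_\zeta(w\cdot0).$$
The right side has highest weight $w\cdot0$ with multiplicity one. By unitriangularity of tilting characters, $T(w\cdot0)$ is a summand of some $X^n$. Theorem B gives $\dim V(T(w\cdot0))\le d$. ∎

## 5. A bound on minimal complexes of simple modules

**Lemma 5.1.** *Consider a root system whose components have Coxeter numbers less than $p$. Let $y$ be in its Weyl group, and put $I=\{\beta>0:y\beta<0\}$. Then*
$$\sum_{\beta\in I}(p-2\operatorname{ht}\beta)\ge0.$$

*Proof.* We may assume the system is irreducible, with Coxeter number $h'$.

In rank two, $I$ is an initial or final segment of the positive roots in angular order. In type $G_2$ the numbers $7-2\operatorname{ht}\beta$, in this order, are $5,-1,1,-3,3,5$. All initial and final sums are positive, which proves that case.

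In the other types we prove the inequality with $h'$ in place of $p$. The operator $v\mapsto\sum_{\gamma>0}\langle v,\gamma^\vee\rangle\gamma$ commutes with the Weyl group, and its trace shows that it is multiplication by $h'$. Also $2\operatorname{ht}\beta=\sum_{\gamma>0}\langle\beta,\gamma^\vee\rangle$. Therefore
$$2(h'-2\operatorname{ht}\beta)=\sum_{\gamma>0}\langle\beta,\gamma^\vee\rangle\big(\langle\gamma,\beta^\vee\rangle-2\big).$$

The term $\gamma=\beta$ vanishes. Group the others by the plane $\Pi$ spanned by $\beta$ and $\gamma$. The same identity, applied to the root system in each plane, gives
$$h'-2\operatorname{ht}\beta=\sum_{\Pi\ni\beta}(h_\Pi-2\operatorname{ht}_\Pi\beta),$$
where $h_\Pi=2$ in type $A_1\times A_1$.

Each $I\cap\Pi$ is an initial or final segment. The numbers $h_\Pi-2\operatorname{ht}_\Pi\beta$ in angular order are
$$A_1\times A_1:\ (0,0),\qquad A_2:\ (1,-1,1),\qquad B_2:\ (2,0,-2,2).$$
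All initial and final sums are nonnegative. Summing over planes proves the lemma. ∎

**Proposition 5.2.** *Let $K$ be a connected reductive group over $k$ whose simple factors have Coxeter numbers less than $p$. Let $2\rho^\vee$ be the sum of its positive coroots. If $\sigma$ is tilting and $\operatorname{Ext}^n_K(L(\lambda),\sigma)\ne0$, then $pn\le\langle\lambda,2\rho^\vee\rangle$.*

*Proof.* First take $\sigma=k$. By linkage, $\lambda+\rho\equiv y\rho$ modulo $p$ times the root lattice, for some $y$ in the Weyl group. By strong linkage [Ja1, II.6.20],
$$n\le\sum_{\alpha>0}\left\lfloor\langle\lambda+\rho,\alpha^\vee\rangle/p\right\rfloor.$$
The residues modulo $p$ of the numbers $\langle\lambda+\rho,\alpha^\vee\rangle$ are, up to order, $\operatorname{ht}\beta^\vee$ for the positive roots $\beta$ with $y\beta>0$, and $p-\operatorname{ht}\beta^\vee$ for those with $y\beta<0$. By Lemma 5.1 for the dual root system, their sum is at least $\langle\rho,2\rho^\vee\rangle$. Hence $pn\le\langle\lambda,2\rho^\vee\rangle$.

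For general $\sigma$ we use a doubling argument in the style of Mazorchuk and Ovsienko [MO]. Let $X$ be the minimal complex of $L=L(\lambda)$. Contravariant duality fixes simple and tilting modules, so $X^{-j}\cong X^j$.

Let $a$ be maximal with $X^a\ne0$. Then $n\le a$. An isomorphism $X^{-a}\to X^a$ defines a chain map $X\to X[2a]$, which is not null-homotopic because $X$ is minimal. Thus $\operatorname{Ext}^{2a}_K(L\otimes L^*,k)\neq0$.

Some composition factor $L(\nu)$ of $L\otimes L^*$ therefore has $\operatorname{Ext}_K^{2a}(L(\nu),k)\ne0$. The first case gives
$$2pa\le\langle\nu,2\rho^\vee\rangle\le2\langle\lambda,2\rho^\vee\rangle.\qquad∎$$

**Lemma 5.3.** *Let $H=H_C$, and let $2\rho_H^\vee$ be the sum of the positive coroots of $H^\circ$. Its weights on $\mathfrak g$ have absolute value at most $2h-2$. In particular, the simple factors of $H^\circ$ have Coxeter numbers at most $h$.*

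*Proof.* Over $\mathbb C$, the cocharacter $2\rho_H^\vee$ comes from an $\mathfrak{sl}_2$-triple in $\mathfrak g$. Its dominant conjugate pairs to at most 2 with each simple root, which gives the bound. We check that this cocharacter does not depend on the field.

Choose $x$ distinguished in a standard Levi subalgebra, and let $\phi$ be given by its Bala–Carter datum. The connected centre $A$ of the Levi subgroup is a maximal torus of $H$. For the grading defined by $\phi$, the map $\operatorname{ad}x:\mathfrak g(0)\to\mathfrak g(2)$ is surjective with kernel $\operatorname{Lie}H$. These facts hold over both $k$ and $\mathbb C$ [Ja2, §§2, 4, 5]. So the roots of $(H^\circ,A)$ are the same over both fields.

The reflections of $(H^\circ,A)$ are induced by elements of the Weyl group of $\dot G$. They are therefore orthogonal for a fixed Weyl-invariant inner product on cocharacters. Hence the roots determine the coroots, and $2\rho_H^\vee$ is the same over both fields.

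The last assertion follows from $\operatorname{Lie}H\subset\mathfrak g$. ∎

**Corollary 5.4.** *Let $m\geq1$, and let $L$ be an irreducible $H\times\mathbb G_m$-subquotient of $\operatorname{Sym}^mN^*$, of weight $j$. Then the minimal tilting complex of the $H$-module $L$ lies in degrees greater than $-j$.*

*Proof.* By (O3), $j\ge2m$. By Lemma 5.3, every $H^\circ$-weight $\lambda$ of $L$ satisfies $\langle\lambda,2\rho_H^\vee\rangle\le2m(h-1)<2mp$. Proposition 5.2 and (O1) give $\operatorname{Ext}_H^n(L,\sigma)=0$ for all $n\ge2m$ and all tilting $\sigma$.

If $X^{-a}$ is the lowest term of the minimal complex, projection onto it is a nonzero element of $\operatorname{Ext}_H^a(L,X^{-a})$. Thus $a<2m\le j$. ∎

## 6. The annihilator is radical

**Lemma 6.1.** *Let $U=\mathfrak g\setminus Z'$, where $Z'$ is a closed union of nilpotent orbits. Let $C\subset U$ be a nilpotent orbit closed in $U$, and let $\sigma$ be a tilting $H_C$-module. For any $S=S(C',\tau)$,*
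$$\operatorname{Hom}^n(\sigma_C,(i_*S)|_U)=0\qquad(n>0).$$

*Proof.* The category $D(U\cap\mathcal N)$ is the Verdier quotient of $D(\mathcal N)$ by the complexes supported on $Z'$ [ArB, §2]. That subcategory is generated by the grading shifts of the $S(C'',\tau'')$ with $C''\subset Z'$. This follows from (S1) by induction on the number of orbits: a sheaf supported on a closed orbit is filtered by irreducible bundles, and each irreducible bundle is represented by a bounded complex of tilting bundles.

A co-$t$-structure descends to the quotient by a subcategory generated by objects of its coheart [Bo, §8.1]. So (S1) and (S2) give
$$\operatorname{Hom}^n(\sigma_C,S|_{U\cap\mathcal N})=0\quad\text{for }n>0\text{ in }D(U\cap\mathcal N).$$

By (2), $i^*\sigma_C$ is an iterated extension of objects $\sigma_C[a]\langle-b\rangle$ with $b\ge a$. Since
$$\operatorname{Hom}^n(\sigma_C[a]\langle-b\rangle,-)=\operatorname{Hom}^{n+b-a}(\sigma_C,-),$$
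adjunction proves the lemma. ∎

**Proposition 6.2.** *Let $Z\subset\mathcal N$ be closed and invariant, with radical ideal sheaf $I_Z\subset\mathcal O_{\mathfrak g}$. If $S=S(C',\tau)$ with $C'\subset Z$, then $\operatorname{Hom}^0(I_Z,i_*S)=0$.*

*Proof.* Let $f:I_Z\to B=i_*S[a]\langle-a\rangle$ be a morphism. It vanishes on $\mathfrak g\setminus Z$, because $B$ does. We add the orbits of $Z$ one at a time, in order of decreasing dimension. It suffices to prove the following: if $U$ is as in Lemma 6.1, $C\subset Z$ is closed in $U$, and $f|_{U\setminus C}=0$, then $f|_U=0$.

Work on $U$, and let $\mathfrak m$ be the ideal sheaf of $C$. Deligne's formula [De] gives
$$\varinjlim_n\operatorname{Ext}^\bullet_U(\mathfrak m^nI_Z,B)\cong\operatorname{Ext}^\bullet_{U\setminus C}(I_Z,B).$$
It also holds equivariantly, because rational group cohomology commutes with filtered colimits. Thus $f$ vanishes on some $\mathfrak m^nI_Z$, and so factors through $Q=I_Z/\mathfrak m^nI_Z$.

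We have $I_Z\subset\mathfrak m$. By the Artin–Rees lemma, $Q$ is a subquotient of $\mathfrak m/\mathfrak m^r$ for large $r$. Since $C$ and $U$ are smooth, $\mathfrak m^m/\mathfrak m^{m+1}$ is the bundle with fibre $\operatorname{Sym}^mN^*$.

Corollary 5.4 now shows that $Q$ is an iterated extension of objects $\sigma_C[-c]\langle-j\rangle$ with $\sigma$ tilting and $c+j>0$. For each of them, Lemma 6.1 gives
$$\operatorname{Hom}^0(\sigma_C[-c]\langle-j\rangle,i_*S)=\operatorname{Hom}^{c+j}(\sigma_C,i_*S)=0.$$
Hence $\operatorname{Hom}(Q,B)=0$ and $f|_U=0$. ∎

**Proof of Theorem A.** Put $T=T(\lambda)$ and $Z=V(T)$. By Proposition 4.2, $Z=\overline{\mathscr O_\lambda}$. The annihilator is contained in $I(Z)$, so we must show that $I(Z)$ kills $\mathrm{id}_T$.

The class $\mathrm{id}_T\in\mathbb H(T^*\otimes T)$ is given by coevaluation. Decompose $T^*\otimes T$ into indecomposables. Each nonzero component of coevaluation is a $G$-map $u:k\to T(C,\tau)$ with $C\subset Z$.

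By (F1) and (S3), $u$ is a finite sum of maps $\Phi(u_a)$ with $u_a:\mathcal O_{\tilde{\mathcal N}}\to E(C,\tau)[a]\langle-a\rangle$. By adjunction, $u_a$ corresponds to a map
$$\mathcal O_{\mathfrak g}\to i_*S(C,\tau)[a]\langle-a\rangle.$$
Its restriction to $I_Z$ vanishes by Proposition 6.2. So $I(Z)$ kills the cohomology class of $u_a$. By (F3), it kills $u$. It therefore kills $\mathrm{id}_T$.

It follows that $I(Z)$ also kills $\mathbb H(T)$. If $\mathbb H(T)\ne0$, then $T=T(C,\tau)$ for some pair, and $\operatorname{supp}\mathbb H(T)=\overline C=Z$ by Proposition 3.4. So the annihilator of $\mathbb H(T)$ is exactly $I(Z)$. ∎

## 7. Tensor cells

By Proposition 3.4, it remains to prove the equivalence in Theorem C. Fix $C$, and write $H=H_C$, $F=F_C$ and $T'=T(C,\tau')$. We use the standard formula
$$\mathcal Tor_a^{\mathcal O_{\mathfrak g}}(\mathcal V,\mathcal V')=\mathcal V\otimes\mathcal V'\otimes\Lambda^a(\text{conormal bundle of }C)\tag{3}$$
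for vector bundles $\mathcal V,\mathcal V'$ on $C$, valid on $\mathfrak g\setminus\partial C$.

### 7.1. If $\tau\le\tau'$, then $T(C,\tau)\le T'$

Suppose $\tau$ is a summand of $\tau'\otimes\sigma$ with $\sigma$ tilting. Put
$$M=\Phi\big(E(C,\tau')\otimes\mu^*P_\sigma\big),$$
and let $X$ be its minimal complex. By (F2), $M$ is an iterated extension of shifts of modules $T'\otimes V^{(1)}$. Each $V^{(1)}$ is represented by a complex of tilting modules. Hence every summand of a term of $X$ is $\le T'$.

By (F3) and the projection formula, $\mathbb H(M)=\mathbb H(i_*S(C,\tau')\otimes P_\sigma)$. Formula (3) and Lemma 3.1 give
$$H^n(FX)=\bigoplus_a\tau'\otimes\sigma\otimes(\Lambda^aN^*)_{n+a}.$$
The weights of $\Lambda^aN^*$ are at least $2a$. So this module is zero for $n<0$ and equals $\tau'\otimes\sigma$ for $n=0$. For $n>0$, only terms with $1\le a\le n$ occur.

By (O3), $\operatorname{Ext}^{n+1}_H(H^n(FX),\tau'\otimes\sigma)=0$ for all $n>0$. The truncation triangle therefore splits, and $\tau'\otimes\sigma$ is a direct summand of $FX$. Thus $\tau$ is a summand of $FX^0$. So $T(C,\tau)$ is a summand of $X^0$, and $T(C,\tau)\le T'$.

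### 7.2. If $T(C,\tau)\le T'$, then $\tau\le\tau'$

Let $\mathcal J$ be the category of tilting $H$-modules that are $\le\tau'$. We identify $K^b(\mathcal J)$ with its essential image in $D^b(\operatorname{Rep}H)$. It is a triangulated subcategory containing $\tau'\otimes L$ for every $H$-module $L$. Put $P=P_{\tau'}$.

**Lemma 7.1.** *If $T''$ is tilting and $V(T'')\subset\overline C$, then $F(\Theta P\otimes T'')\in K^b(\mathcal J)$.*

*Proof.* Consider the triangulated functor $\Xi(Q)=F(\Theta Q\otimes T'')$ on $D(\mathfrak g)$.

Call $Q$ *tilting-free* if it is a finite sum of objects $V\otimes\mathcal O\langle b\rangle$ with $V$ a tilting $\dot G$-module. These objects generate $D(\mathfrak g)$. They have no higher extensions, since $k[\mathfrak g]$ has a good filtration [Ja1, II.4.22]. So $P$ is represented by a bounded complex $P^\bullet$ of tilting-free objects.

For tilting-free $Q$, the object $\Theta Q$ is a sum of shifts of $G_1$-trivial modules. The cup product
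$$\mathbb H(\Theta Q)\otimes_R\mathbb H(T'')\to\mathbb H(\Theta Q\otimes T'')$$
is therefore an isomorphism. Writing $Q_x$ for the fibre at $x$, Lemma 3.1 gives
$$H^n(\Xi Q)\cong(Q_x)_n\otimes FT'',$$
naturally in $Q$. These modules are tilting by (O2), so $\Xi Q$ is the sum of its shifted cohomology modules.

Write $\overline{\operatorname{Hom}}$ for maps of tilting $H$-modules modulo those factoring through $\mathcal J$. For a tilting $H$-module $\sigma$, define a cohomological functor on $D(\mathfrak g)$ by
$$h_\sigma^n(Q)=H^n\big(\overline{\operatorname{Hom}}(\sigma,\Xi Q)\big).$$
There is a spectral sequence $E_1^{m,n}=h_\sigma^n(P^m)\Rightarrow h_\sigma^{m+n}(P)$. By the preceding paragraph, its $n$-th row is the complex
$$\overline{\operatorname{Hom}}\big(\sigma,(P^\bullet_x)_n\otimes FT''\big).$$

The cohomology modules of $(P_x^\bullet)_n$ are $\tau'\otimes(\Lambda^aN^*)_n$. So $(P_x^\bullet)_n\otimes FT''$ is homotopy equivalent to a complex in $\mathcal J$, and the row is exact. Hence $h^\bullet_\sigma(P)=0$ for all $\sigma$.

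Suppose the minimal complex of $\Xi P$ had an indecomposable summand $\sigma\notin\mathcal J$. Choose one in the highest possible degree $n$. Its inclusion is a cocycle modulo $\mathcal J$, and minimality prevents it from being a coboundary. This contradicts $h_\sigma^n(P)=0$. ∎

Let $X$ be the minimal complex of $\Theta P$, and let $Y$ be that of $X^*\otimes X$. The terms of $X^*$ have support varieties in $\overline C$ by Theorem B. Lemma 7.1 thus gives $FY\in K^b(\mathcal J)$. As $FY$ is minimal, all its terms lie in $\mathcal J$.

By Proposition 3.4, $T'$ occurs in $X$. Lemma 3.3 gives a summand $T_0=T(C_0,\tau_0)$ of $Y^0$, with $C_0\subset\overline C$, and a map $u:k\to T_0$ such that $\mathrm{id}_{T'}\otimes u$ splits. Since $T'\le T_0$, we also have $\overline C\subset\overline{C_0}$. Thus $C_0=C$, and $\tau_0\in\mathcal J$.

Now let $T=T(C,\tau)\le T'$. The property that $\mathrm{id}\otimes u$ splits passes to tensor products and summands, so $\mathrm{id}_T\otimes u$ splits. Its image under $F$ factors as
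$$\tau\xrightarrow{\ \mathrm{id}\otimes u_x\ }\tau\otimes\tau_0\xrightarrow{\ \cup\ }F(T\otimes T_0),$$
where $u_x\in\tau_0^H$ is the value at $x$ of $u\in\mathbb H(T_0)$. The composite is a split monomorphism, hence so is the first arrow. Therefore $\tau\le\tau_0\le\tau'$. This completes the proof of Theorem C. ∎

## References

- [ABG] S. Arkhipov, R. Bezrukavnikov, V. Ginzburg, *Quantum groups, the loop Grassmannian, and the Springer resolution*, J. Amer. Math. Soc. 17 (2004).
- [AH1] P. Achar, W. Hardesty, *Co-t-structures on derived categories of coherent sheaves and the cohomology of tilting modules*, arXiv:2012.06098.
- [AH2] P. Achar, W. Hardesty, *Silting complexes of coherent sheaves and the Humphreys conjecture*, Duke Math. J. 173 (2024), 2397–2445; arXiv:2106.04268.
- [AHR1] P. Achar, W. Hardesty, S. Riche, *On the Humphreys conjecture on support varieties of tilting modules*, Transform. Groups 24 (2019); arXiv:1707.07740.
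- [AHR2] P. Achar, W. Hardesty, S. Riche, *Conjectures on tilting modules and antispherical p-cells*, arXiv:1812.09960.
- [An] H. H. Andersen, *Cells in affine Weyl groups and tilting modules*, in Representation Theory of Algebraic Groups and Quantum Groups, Adv. Stud. Pure Math. 40 (2004).
- [AR1] P. Achar, S. Riche, *Reductive groups, the loop Grassmannian, and the Springer resolution*, Invent. Math. 214 (2018); arXiv:1602.04412.
- [AR2] P. Achar, S. Riche, *Dualité de Koszul formelle et théorie des représentations des groupes algébriques réductifs en caractéristique positive*, in SMF 2018: Congrès de la Société Mathématique de France.
- [AR3] P. Achar, S. Riche, *Tilting modules for reductive algebraic groups: characters and support varieties*, contribution to the Proceedings of the ICM 2026; arXiv:2511.05063.
- [ArB] D. Arinkin, R. Bezrukavnikov, *Perverse coherent sheaves*, Mosc. Math. J. 10 (2010).
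- [Be] R. Bezrukavnikov, *Cohomology of tilting modules over quantum groups and t-structures on derived categories of coherent sheaves*, Invent. Math. 166 (2006).
- [Bo] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)*, J. K-Theory 6 (2010).
- [De] P. Deligne, appendix to R. Hartshorne, *Residues and Duality*, Lecture Notes in Math. 20, Springer, 1966.
- [Gr] J. Gruber, *Tensor ideals for quantum groups via minimal tilting complexes*, arXiv:2211.10037.
- [Ha] W. Hardesty, *On support varieties and the Humphreys conjecture in type A*, Adv. Math. 329 (2018); arXiv:1507.00970.
- [Hu] J. E. Humphreys, *Comparing modular representations of semisimple groups and their Lie algebras*, in Modular Interfaces, AMS/IP Stud. Adv. Math. 4 (1997).
- [Ja1] J. C. Jantzen, *Representations of Algebraic Groups*, 2nd ed., Amer. Math. Soc., 2003.
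- [Ja2] J. C. Jantzen, *Nilpotent orbits in representation theory*, in Lie Theory, Progr. Math. 228, Birkhäuser, 2004.
- [MO] V. Mazorchuk, S. Ovsienko, *Finitistic dimension of properly stratified algebras*, Adv. Math. 186 (2004).
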